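\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\FG}{\mathrm{FG}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Sm}{\mathrm{Sm}/k}
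\newcommand{\et}{\mathrm{et}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\gm}{\mathrm{gm}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Rigidity of tame motives at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

Let $k$ be a perfect field of characteristic $p>0$. For $m$ prime to $p$, the rigidity theorem of Suslin and Voevodsky \cite{SV,Voe} identifies \'etale motives with $\Z/m$-coefficients with complexes of Galois modules. At $p$ nothing is left to identify, since the Artin--Schreier sequence kills all \'etale motives with $\Z/p$-coefficients. The tame topology of H\"ubner and Schmidt \cite{HS} avoids this collapse: under resolution of singularities, tame homotopy groups \cite{Sch} and tame motivic cohomology \cite{Mer} are homotopy invariant.

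In this paper we determine the resulting category of motives. Again assuming resolution of singularities (Definition~\ref{ros}), we construct a symmetric monoidal equivalence
\[
\DM_t(k)^\wedge_p\ \simeq\ D(k^{\mathrm{Syn}})
\]
between $p$-complete tame motives and the $F$-gauges of Fontaine and Jannsen (Theorem~\ref{main}). So the $p$-part of the theory is semilinear algebra. We deduce that a geometric tame motive with \emph{integral} coefficients is the same as a geometric \'etale motive together with an $F$-gauge lattice in its crystalline realization (Theorem~\ref{integral}). Milne and Ramachandran \cite{MR} proposed to define integral motives by a gluing of this kind. It turns out that the tame topology performs this gluing.

The closest earlier result is due to Merici \cite{Mer}. Under a stronger resolution hypothesis, he computed the cohomology represented by the unit of $\DM_t(k,\Z/p^r)$ and constructed a de Rham--Witt realization of effective tame motives. Our method rests on the motivic spectra of Annala, Hoyois and Iwasa \cite{AI,AHI1,AHI2}, whose relation to $F$-gauges was studied by Carmeli and Feng \cite{CF}.

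\section{Tame motives}

Throughout, $W$ is the ring of Witt vectors of $k$ with Frobenius $\sigma$, and $\Sm$ is the category of smooth separated $k$-schemes of finite type. We work with stable $\infty$-categories and write $\map$ for mapping spectra. Tensor products and quotients of complexes are derived. For a presentable stable category $\cC$, let $\cC^\wedge$ be the category of $p$-complete objects and $\cC_{p^\infty}$ the category of objects $N$ with $N[1/p]=0$. Completion gives an equivalence $\cC_{p^\infty}\simeq\cC^\wedge$.

\begin{definition}[\cite{HS}]
An \'etale covering $(U_i\to X)$ in $\Sm$ is \emph{tame} if, for every $x\in X$, every valuation of $k(x)$ which is trivial on $k$ has an at most tamely ramified extension to the residue field of a point above $x$ in some $U_i$.
\end{definition}

Let $\tau\in\{\Nis,t,\et\}$ be the Nisnevich, tame or \'etale topology. The category $\DM_\tau(k)$ is obtained from the derived category of $\tau$-sheaves with transfers by $\A^1$-localization and $\otimes$-inversion of $\Z(1)$, see \cite[\S2]{Mer}. It is generated by the motives $M(X)(n)$ with $X\in\Sm$ and $n\in\Z$. The thick subcategory generated by them is the category $\DM_\tau^\gm(k)$ of \emph{geometric} motives. We write $\DM_\tau(k,\Z/p^r)$ for the category of $\Z/p^r$-modules in $\DM_\tau(k)$, and $\nu_r(n)=W_r\Omega^n_{\log}$ for the logarithmic de Rham--Witt sheaves, which are \'etale sheaves on $\Sm$.

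We will use the following known results.

\begin{theorem}\label{tamefacts}
Let $X\in\Sm$.
\begin{enumerate}[\rm (i)]
\item (Transfers, \cite[\S16]{HS}, \cite[\S2]{Mer}) Morphisms from $\Z_{\mathrm{tr}}(X)$ in the derived category of tame sheaves with transfers compute tame cohomology. The functors $\DM_\Nis(k)\to\DM_t(k)\to\DM_\et(k)$ are symmetric monoidal Bousfield localizations, and the second is given by inverting $p$.
\item (Colimits, \cite[Theorem 4.5]{HS}) The functors $H^q_t(X,-)$ commute with filtered colimits.
\item (Projective schemes, \cite[Proposition 8.2]{HS}) If $X$ is projective and $G$ is an \'etale sheaf, then $\RG_t(X,G)\simeq\RG_\et(X,G)$.
\item (Compactifications, \cite[Theorems 1 and 4]{MRS}) If $X$ is quasi-projective and $G$ is a tame sheaf of $\Z_{(p)}$-modules on $X$, there is a natural equivalence
\[
\RG_t(X,G)\simeq\colim_{j:X\hookrightarrow\tilde X}\RG_\et(\tilde X,G_{\tilde X}),
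\]
where $\tilde X$ runs through the projective compactifications of $X$. The sheaf $G_{\tilde X}$ is $p$-primary torsion if $G$ is, and it equals $j_*G$ if $G$ is an \'etale sheaf.
\item (Motivic complexes, \cite{GL}, \cite{Mor}) For the Nisnevich topology we have $\Z/p^r(n)\simeq\nu_r(n)[-n]$, compatibly with products and with change of $r$, and the product $\nu_r(1)^{\otimes n}\to\nu_r(n)$ is surjective.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{compact}
The objects $M(X)(n)/p$ are compact generators of $\DM_t(k)^\wedge$. For $M\in\DM_t^\gm(k)$ and $N\in\DM_t(k)$ we have
\[
\map(M,N)[1/p]\simeq\map(M,N[1/p]).
\]
\end{lemma}

\begin{proof}
A $k$-scheme of finite type and dimension $d$ has \'etale $p$-cohomological dimension at most $d+1$. By Theorem~\ref{tamefacts}(ii),(iv), the functors $\RG_t(X,-)$ therefore commute with direct sums of complexes with $p$-primary torsion cohomology sheaves.

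An object of $\DM_t(k)$ is a sequence of $\A^1$-local complexes $N_i$ with equivalences $N_i\simeq\underline{\mathrm{Hom}}(\Z(1)[2],N_{i+1})$. Consider the objects for which all $N_i$ have $p$-primary torsion cohomology sheaves. By the above, their direct sums are computed termwise. So they form a localizing subcategory on which $\map(M,-)$ commutes with colimits for geometric $M$. This subcategory contains all objects $N/p^r$. The first assertion follows from $\map(M/p,N)=\map(M,N/p)[-1]$. The second follows because the cone of $N\to N[1/p]$ is $\colim_rN/p^r$.
\end{proof}

\section{\texorpdfstring{$F$}{F}-gauges}

We recall the derived version \cite[\S\S3.3, 4.2]{Bha} of the definition in \cite{FJ}. Consider the graded ring
\[
R=W[u,t]/(ut-p),\qquad\deg u=1,\quad\deg t=-1.
\]
A \emph{gauge} is a complex $M=\bigoplus_iM^i$ of graded $R$-modules whose pieces $M^i$ are $p$-complete. Let $M^\infty$ and $M^{-\infty}$ be the $p$-completed colimits of the $M^i$ along $u$ and along $t$, respectively.

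\begin{definition}
An \emph{$F$-gauge} is a gauge $M$ together with an equivalence $\varphi:\sigma^*M^\infty\simeq M^{-\infty}$. We write $\FG(k)=D(k^{\mathrm{Syn}})$ for the category of $F$-gauges and $\FG(k,\Z/p^r)$ for the category of $\Z/p^r$-modules in it. The $F$-gauges which are perfect over $R$ form the subcategory $\Perf(k)$.
\end{definition}

The category $\FG(k)$ is presentably symmetric monoidal under the completed tensor product over $R$, with unit $\one=R$. Perfect $F$-gauges are dualizable. Twists are defined by $M\{n\}^i=M^{i+n}$. We have
\begin{equation}\label{sections}
\RG(M):=\map(\one,M)=\fib\bigl(M^0\xrightarrow{\ \varphi-\mathrm{can}\ }M^{-\infty}\bigr).
\end{equation}
In particular, $P/p$ is compact for every $P\in\Perf(k)$. The \emph{Hodge} and \emph{de Rham specializations}
\[
M_\Hdg=M\otimes_RR/(u,t),\qquad M_\dR=(M/p)^{-\infty}
\]
are symmetric monoidal functors to graded and to ungraded complexes of $k$-vector spaces. We say that $M$ has \emph{bounded weights} if $(M/t)^i=0$ for $i\ll0$ and $(M/u)^i=0$ for $i\gg0$.

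\begin{theorem}[{\cite[\S\S3.3, 4.2, 4.4]{Bha}, \cite[\S8]{BMS}}]\label{gaugefacts}
The Nygaard filtration $\cH(X)^i=\RG(X,\mathcal N^{\ge i}W\Omega_X^\bullet)$ defines an \'etale sheaf $\cH$ on $\Sm$ with values in commutative algebras in $\FG(k)$, with $\cH(\Spec k)=\one$. It has the following properties.
\begin{enumerate}[\rm (i)]
\item $\cH(X)$ has bounded weights. It is perfect if $X$ is projective.
\item $\cH(X)_\dR\simeq\RG_\dR(X/k)$. Up to a Frobenius twist of $k$, there is a natural multiplicative equivalence $\cH(X)_\Hdg\simeq\bigoplus_i\RG(X,\Omega^i)[-i]$.
\item For $n\ge0$ we have $\RG(\cH(X)\{n\})/p^r\simeq\RG_\et(X,\nu_r(n))[-n]$, compatibly with products and with change of $r$. The resulting first Chern classes specialize to those in Hodge cohomology.
\end{enumerate}
\end{theorem}

The next lemma is standard.

\begin{lemma}\label{kunneth}
We have $\cH(X)\otimes\cH(Y)\simeq\cH(X\times Y)$. The functor $\cH$ sends blow-up squares with smooth centre to cartesian squares. The class $c_1(\cO(1))$ induces an equivalence $\one\oplus\one\{-1\}[-2]\simeq\cH(\PP^1)$.
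\end{lemma}

\begin{proof}
Gauges of bounded weights are closed under cones and tensor products. Suppose that $M$ has bounded weights and $M_\Hdg=0$. Then $u$ is invertible on $M/t$, which vanishes in low degrees, so $M/t=0$. Similarly $M/u=0$. Thus $p=ut$ is invertible on $M$, and $M=0$ by completeness. This reduces the three assertions to the corresponding ones for Hodge cohomology; see \cite{Gro} for blow-ups.
\end{proof}

\begin{lemma}\label{generic}
Let $N\in\FG(k,\F_p)$ satisfy $N\otimes_{R/p}k=0$. If $N^{-\infty}=0$ or $\RG(N)=0$, then $N=0$.
\end{lemma}

\begin{proof}
The cokernel of the injection $R/p=k[u,t]/(ut)\to k[u^{\pm1}]\times k[t^{\pm1}]$ is a union of graded modules of finite length. Its tensor product with $N$ vanishes, hence $N^i\simeq N^\infty\oplus N^{-\infty}$ for all $i$. Now \eqref{sections} gives $\RG(N)\simeq N^\infty$. We conclude using $\sigma^*N^\infty\simeq N^{-\infty}$.
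\end{proof}

\section{Realization of motives of projective varieties}

The functor $\cH$ is not homotopy invariant, so it does not factor through motives. We compare the two theories inside the category $\MS$ of non-$\A^1$-invariant motivic spectra over $k$. The idea of using Atiyah duality in $\MS$ for such a purpose comes from \cite{AHI2}; see also \cite{AP,CF}. We write $X_+\in\MS$ for the suspension spectrum of $X$ and $T$ for that of $(\PP^1,\infty)$.

\begin{theorem}[{\cite[\S1]{AI}, \cite{AHI1}, \cite{AHI2}}]\label{msfacts}
The following hold.
\begin{enumerate}[\rm (i)]
\item (Universal property) The functor $\Sm\to\MS$ is initial among symmetric monoidal functors to stable presentably symmetric monoidal categories which send $\varnothing$ to $0$, send Nisnevich squares and blow-up squares with smooth centre to pushouts, and make $T$ invertible.
\item (Algebras) For $A\in\MS$ put $A^{(n)}(X)=\map(X_+,T^{n}\otimes A)$, $n\ge0$. This embeds the commutative algebras in $\MS$ fully faithfully into the category of pairs $(A^{(\bullet)},c)$. Here $A^{(\bullet)}$ is a commutative algebra, for Day convolution, in symmetric sequences of Nisnevich sheaves of spectra, and $c:T\to A^{(1)}$ is a morphism.
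\item (Atiyah duality) A virtual vector bundle $\xi$ on $Y\in\Sm$ has a Thom spectrum $\Th_Y(\xi)$, which depends up to equivalence only on the class of $\xi$ in $K_0(Y)$. For a vector bundle $V$ we have
\[
\Th_Y(V-\cO^m)=T^{-m}\otimes\bigl(\PP(V\oplus\cO)/\PP(V)\bigr).
\]
If $Y$ is projective, then $Y_+$ is dualizable with dual $\Th_Y(-\Omega_Y)$.
\end{enumerate}
\end{theorem}

For $\tau\in\{\Nis,t\}$, let $\DM_\tau^\proj(k)\subset\DM_\tau(k)^\wedge$ be the thick subcategory generated by the completions of the motives $M(Y)(n)$ with $Y$ smooth and projective. We consider the following condition.

\begin{itemize}
\item[$(\mathrm H_\tau)$] For all $X\in\Sm$, $r\ge1$ and $n\ge0$, the map
\[
\RG_\tau(X,\nu_r(n))[-n]\longrightarrow\map_{\DM_\tau(k)}(M(X),\Z/p^r(n))
\]
given by Theorem~\ref{tamefacts}(v) is an equivalence.
\end{itemize}

Condition $(\mathrm H_\Nis)$ holds by Voevodsky's homotopy invariance and cancellation theorems \cite{Voe,Voe2}. We return to $(\mathrm H_t)$ in Section~\ref{hisect}.

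\begin{proposition}\label{realization}
Assume $(\mathrm H_\tau)$. Then there is an exact symmetric monoidal functor
\[
\rho_\tau:\DM_\tau^\proj(k)\longrightarrow\Perf(k)
\]
with $\rho_\tau(\Z(1))\simeq\one\{1\}$ and with an equivalence $\rho_\tau(M(Y))\simeq\cH(Y)^\vee$ of functors on smooth projective schemes. For $\tau=t$, this functor is fully faithful.
\end{proposition}

\begin{proof}
\emph{Step 1: duals.} Let $\cP\subset\MS$ be the thick subcategory generated by the objects $T^n\otimes Y_+$ with $n\in\Z$ and $Y$ smooth and projective. It is closed under tensor products, and we claim that it is closed under duals. Choose exact sequences of vector bundles on $Y$
\[
0\to K\to\cO(-m)^{e}\to\Omega_Y\to0,\qquad 0\to\cO(-m)\to\cO^{f}\to Q\to0.
\]
Then $-[\Omega_Y]=[K\oplus Q^e]-ef$ in $K_0(Y)$, and the claim follows from Theorem~\ref{msfacts}(iii).

\smallskip
\emph{Step 2: two algebras.} Let $\cG\subset\FG(k)$ be a small thick subcategory which is closed under tensor products and contains $\Perf(k)$ and all $\cH(X)$. We have colimit preserving symmetric monoidal functors
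\[
a:\MS\to\DM_\tau(k)^\wedge,\qquad b:\MS\to\mathrm{Ind}(\cG^\op).
\]
The first is the canonical one, which factors through $\SH(k)$. The second extends $\cH$ and exists by Lemma~\ref{kunneth} and Theorem~\ref{msfacts}(i). Applying the right adjoints to the unit objects, we obtain commutative $\Z$-algebras $A$ and $B$ in $\MS$. They are $p$-complete, so they are the limits of the towers of algebras $A_r=A\otimes_\Z\Z/p^r$ and $B_r=B\otimes_\Z\Z/p^r$. By $(\mathrm H_\tau)$, Lemma~\ref{kunneth} and Theorem~\ref{gaugefacts}(iii),
\begin{equation}\label{terms}
A_r^{(n)}=\RG_\tau(-,\nu_r(n))[n],\qquad B_r^{(n)}=\RG_\et(-,\nu_r(n))[n].
\end{equation}

\smallskip
\emph{Step 3: a morphism of commutative algebras $A\to B$.} Both $A_r^{(\bullet)}$ and $B_r^{(\bullet)}$ are commutative algebras in symmetric sequences of $\tau$-sheaves of spectra. Call such a sequence connective if its $n$-th term is $n$-connective for every $n$. This defines a $t$-structure which is compatible with Day convolution. Hence the connective cover of a commutative algebra is a commutative algebra mapping to it, and the commutative algebras lying in the heart form an ordinary category.

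By \eqref{terms}, the algebra $A_r^{(\bullet)}$ lies in the heart, and so does the connective cover $C_r^{(\bullet)}$ of $B_r^{(\bullet)}$. Both have first term $\nu_r(1)[1]$. So both receive a map from the free commutative algebra in the heart on this first term. On $\pi_n$ of the $n$-th terms, each of these two maps is, up to sign, the product
\[
\nu_r(1)^{\otimes n}\longrightarrow\nu_r(n).
\]
By Theorem~\ref{tamefacts}(v), the two maps are thus surjective with the same kernel. Therefore the identification of the first terms extends uniquely to an isomorphism of algebras $A_r^{(\bullet)}\cong C_r^{(\bullet)}$. By uniqueness, these isomorphisms form an isomorphism of towers. Composing with $C_r^{(\bullet)}\to B_r^{(\bullet)}$ and passing to the limit, we obtain a morphism of algebras $A^{(\bullet)}\to B^{(\bullet)}$.

The classes $c$ of $A$ and of $B$ both give $\pm c_1(\cO(1))$ in $\pi_0\map(T,B^{(1)})\cong\Z_p$. After changing the identification of the first terms by a sign if necessary, they agree. Theorem~\ref{msfacts}(ii) now provides a morphism $A\to B$ of commutative algebras in $\MS$. On the terms \eqref{terms} it is, up to sign, the change of topology map.

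\smallskip
\emph{Step 4: the functor.} The algebra maps $a(A)\to\one$ and $b(A)\to b(B)\to\one$ define symmetric monoidal functors on $A$-modules,
\[
a_A(N)=a(N)\otimes_{a(A)}\one,\qquad b_A(N)=b(N)\otimes_{b(A)}\one,
\]
whose composites with $A\otimes-$ are $a$ and $b$. For $P,Q\in\cP$, duality and adjunction give
\begin{gather*}
\map_A(A\otimes P,A\otimes Q)=\map(P\otimes Q^\vee,A)=\map(aP,aQ),\\
\map(bP,bQ)=\map(P\otimes Q^\vee,B),
\end{gather*}
and $b_A$ acts on these spectra through $A\to B$. Let $\cP_A$ be the thick subcategory generated by $A\otimes\cP$. The first line shows that $a_A:\cP_A\to\DM_\tau^\proj(k)$ is an equivalence. The functor $b_A$ sends $\cP_A$ to $\Perf(k)^\op$, and we put $\rho_\tau=(-)^\vee\circ b_A\circ a_A^{-1}$.

Finally let $\tau=t$. By Step 1, $\rho_t$ is fully faithful if $\map(P,A)\to\map(P,B)$ is an equivalence for all $P\in\cP$. Since $T$ is a direct summand of $\PP^1_+$, it suffices to treat $P=T^{-n}\otimes Y_+$ with $n\ge0$ and $Y$ smooth and projective. This case follows from \eqref{terms} and Theorem~\ref{tamefacts}(iii).
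\end{proof}

\section{A generator for \texorpdfstring{$F$}{F}-gauges}

The question whether smooth projective varieties generate $\FG(k)$ goes back to \cite[\S4.4]{Bha}. To the best of our knowledge, the positive answer and the idea of using the endomorphisms of a supersingular elliptic curve are due to \cite{CF}. We give a complete proof of the form that we need.

Fix a finite extension $k'/k$ and a supersingular elliptic curve $E$ over $k'$ whose geometric endomorphisms are all defined over $k'$. Such a curve is obtained by base change from a finite field. We regard $E^2=E\times_{k'}E$ as a $k$-scheme.

\begin{proposition}\label{generator}
Let $N\in\FG(k)$. If $\map(\cH(E^2)^\vee\{n\},N)=0$ for all $n\in\Z$, then $N=0$.
\end{proposition}

\begin{proof}
The hypothesis says that $\RG(\cH(E^2)\otimes N\{n\})=0$ for all $n$. Replacing $N$ by $N\otimes_WW(k')$, we may assume $k'=k$. Applying $\rho_\Nis$ to the standard decomposition of the motive of $E$, we obtain
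\[
\cH(E)=\one\oplus H[-1]\oplus\one\{-1\}[-2],\qquad H^\vee\simeq H\{1\}.
\]
Here $H_\dR=H^1_\dR(E)$, and $H_\Hdg$ has dimension one in each of the degrees $0$ and $1$ of the grading. Put $V=H^\vee\otimes H$. Up to twist and shift, $\one$ and $V$ are direct summands of $\cH(E^2)$. Hence
\begin{equation}\label{vanish}
\RG(S\otimes N\{n\})=0\quad\text{for all }n
\end{equation}
whenever $S$ lies in the thick subcategory generated by $\one$ and $V$. We construct such an $S$ with $S^{-\infty}=0$ and $S_\Hdg\ne0$.

The ring $\End(E)\otimes\Z_p$ is the maximal order of the quaternion division algebra over $\mathbb Q_p$. So there are $\omega,\Pi\in\End(E)$ such that the characteristic polynomial of $\omega$ is irreducible modulo $p$ and that of $\Pi$ is an Eisenstein polynomial. Both act on the plane $H^1_\dR(E)=H^1_{\mathrm{crys}}(E)/p$ and preserve the line $H^0(E,\Omega^1)$. The operator $\omega$ has two distinct eigenvalues. The operator $\Pi$ is nilpotent, and it is nonzero because its determinant on $H^1_{\mathrm{crys}}(E)$ has valuation one. Hence $1,\omega,\Pi$ is a $k$-basis of the space of all operators preserving this line. This space is the kernel of the nonzero linear form $x\mapsto\tr(\Pi x)$.

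Endomorphisms of $E$ define morphisms $\one\to V$, and evaluation defines the trace $V\to\one$. We obtain a sequence in $\FG(k,\F_p)$
\[
(\one/p)^3\xrightarrow{\ (1,\,\omega,\,\Pi)\ }V/p\xrightarrow{\ \tr(\Pi\,\cdot\,)\ }\one/p,
\]
which becomes short exact after applying $(-)^{-\infty}$. The composite is null, since $\pi_0\End(\one/p)=\F_p$ in $\FG(k,\F_p)$ is detected by $(-)^{-\infty}$. Choose a nullhomotopy and let $S$ be the total complex, regarded as an object of $\FG(k)$. Then $S^{-\infty}=0$. Moreover $S_\Hdg\neq0$, because only the middle term contributes to degree $1$ of the grading.

By \eqref{sections} and \eqref{vanish}, we have $(S\otimes N)^n=\RG(S\otimes N\{n\})=0$ for all $n$. Thus $S_\Hdg\otimes_kN_\Hdg=0$, and so $N_\Hdg=0$. Applying \eqref{vanish} to $\one/p$, we also get $\RG(N/p)=0$. Lemma~\ref{generic} shows $N/p=0$, hence $N=0$.
\end{proof}

\section{Homotopy invariance of tame motivic cohomology}\label{hisect}

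A \emph{good compactification} of $X\in\Sm$ is a smooth projective scheme $\bar X$ containing $X$ as a dense open subscheme whose complement $D$ is a strict normal crossing divisor.

\begin{definition}\label{ros}
By \emph{resolution of singularities over $k$} we mean the statement that every projective compactification of a smooth $k$-scheme $X$ is dominated by a good compactification of $X$.
\end{definition}

\begin{remark}
Resolution of singularities in positive characteristic has recently been announced; see \cite{Ano} and the discussion in \cite[Appendix B]{MSL}. We have not verified the announcement and keep the statement as a hypothesis. It was not used in the preceding sections.
\end{remark}

Merici \cite{Mer} proved $(\mathrm H_t)$ assuming in addition that modifications of smooth schemes are dominated by sequences of blow-ups in smooth centres. The next lemma makes this assumption unnecessary. Its last step is the argument of \cite{AHI2,AP} for the independence of the compactification.

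\begin{lemma}\label{independence}
Let $\pi:(\bar X',D')\to(\bar X,D)$ be a morphism of good compactifications of $X$. Then
\[
\pi^*:H^q(\bar X,\Omega^i(\log D))\longrightarrow H^q(\bar X',\Omega^i(\log D'))
\]
is an isomorphism for all $i$ and $q$.
\end{lemma}

\begin{proof}
We may assume that $X$ is connected of dimension $d$. Let $\alpha\ne0$ be a class in the source. By Serre duality there is $\beta\in H^{d-q}(\bar X,\Omega^{d-i}(\log D)(-D))$ with $\alpha\beta\ne0$ in $H^d(\bar X,\Omega^d)$. Since $\pi^*D\ge D'$, the class $\beta$ pulls back to the corresponding group on $\bar X'$. The map $\Omega^d_{\bar X}\to R\pi_*\Omega^d_{\bar X'}$ is split by the trace, so $\pi^*\alpha\cdot\pi^*\beta\ne0$. Hence $\pi^*$ is injective.

By Serre duality again, it remains to show that $\dim H^q(\bar X,\Omega^i(\log D)(-D))$ depends only on $X$, for all $i$ and $q$. For a set $I$ of components of $D$, let $D_I$ be their intersection, with $D_\varnothing=\bar X$. Let $Q\in\SH(k)$ be the total cofibre of the cube $I\mapsto(D_I)_+$. It is dualizable. By the localization property \cite[\S2.4]{CD}, its dual is $f_!\one$, where $f:X\to\Spec k$ is the structure map. So $Q$ depends only on $X$ up to equivalence.

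The image of $Q$ in $\DM_\Nis(k)^\wedge$ lies in $\DM_\Nis^\proj(k)$. Applying $\rho_\Nis$ and dualizing, we see that the total fibre of $I\mapsto\cH(D_I)$ depends only on $X$. In degree $i$, its Hodge specialization is $\RG(\bar X,\Omega^i(\log D)(-D))[-i]$, by the exact sequence
\[
0\to\Omega^i_{\bar X}(\log D)(-D)\to\Omega^i_{\bar X}\to\bigoplus_{|I|=1}\Omega^i_{D_I}\to\bigoplus_{|I|=2}\Omega^i_{D_I}\to\cdots.\qedhere
\]
\end{proof}

\begin{theorem}\label{hi}
Assume resolution of singularities over $k$. For $X\in\Sm$, $r\ge1$ and $n\ge0$, pullback and the product with $c_1(\cO(1))$ induce equivalences
\begin{gather*}
\RG_t(X,\nu_r(n))\simeq\RG_t(\A^1_X,\nu_r(n)),\\
\RG_t(X,\nu_r(n))\oplus\RG_t(X,\nu_r(n-1))[-1]\simeq\RG_t(\PP^1_X,\nu_r(n)),
\end{gather*}
where $\nu_r(-1)=0$. Consequently, $(\mathrm H_t)$ holds.
\end{theorem}

\begin{proof}
By Mayer--Vietoris we may assume that $X$ is quasi-projective. Theorem~\ref{tamefacts}(v) gives exact sequences $0\to\nu_{r-1}(n)\to\nu_r(n)\to\nu_1(n)\to0$ of Nisnevich sheaves, hence of tame sheaves. So we may assume $r=1$.

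Let $j:X\to\bar X$ be a good compactification. Let $Z^n$ and $B^n$ be the closed and the exact forms in $\Omega^n(\log D)$, and let $C$ be the Cartier operator \cite[Theorem 7.2]{Kat}. On $\bar X_\et$ we have exact sequences
\begin{gather*}
0\to Z^n\to\Omega^n(\log D)\xrightarrow{d}B^{n+1}\to0,\qquad
0\to B^n\to Z^n\xrightarrow{C}\Omega^n(\log D)\to0,\\
0\to j_*\nu_1(n)\to Z^n\xrightarrow{1-C}\Omega^n(\log D)\to0.
\end{gather*}
We recall why the last one is exact. Over $X$ this is classical. A section of $j_*\nu_1(n)$ is generically a sum of forms $d\log x_1\wedge\dots\wedge d\log x_n$, so it has logarithmic poles along $D$. This identifies the kernel. Locally, $\Omega^n(\log D)$ has a basis of such forms $\eta$, and $(1-C)(g^p\eta)=(g^p-g)\eta$. This gives surjectivity.

By induction on $n$, starting with $B^0=0$, a morphism of pairs which induces an isomorphism on the cohomology of all $\Omega^n(\log D)$ does the same for all $Z^n$, $B^n$ and $j_*\nu_1(n)$. Good compactifications are cofinal by assumption. So Lemma~\ref{independence} and Theorem~\ref{tamefacts}(iv) show that
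\[
\RG_t(X,\nu_1(n))\simeq\RG_\et(\bar X,j_*\nu_1(n))
\]
for \emph{every} good compactification.

We compactify both $\A^1_X$ and $\PP^1_X$ by $\bar X\times\PP^1$. The analogues of the two asserted equivalences for logarithmic Hodge cohomology follow from the K\"unneth formula, since
\[
\RG(\PP^1,\cO)=k,\qquad\RG(\PP^1,\Omega^1(\log\infty))=0,\qquad\RG(\PP^1,\Omega^1)=k[-1].
\]
Right multiplication by sections of $\nu_1(1)$ commutes with $d$ and $C$. Hence the three exact sequences are compatible with the product with $c_1(\cO(1))$, and the same induction proves both equivalences.

They say that the spectrum of tame sheaves with transfers $(\nu_r(n)[n])_{n\ge0}$ is an $\Omega$-spectrum with $\A^1$-local terms. By Theorem~\ref{tamefacts}(v), it is termwise $\A^1$-equivalent to the suspension spectrum of $\Z/p^r$. So it represents $\Z/p^r$ in $\DM_t(k)$, which is $(\mathrm H_t)$.
\end{proof}

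\begin{remark}
The proof of \'etale rigidity in \cite{Voe} uses that every homotopy invariant \'etale sheaf of $\Z[1/p]$-modules with transfers has homotopy invariant cohomology. The tame analogue at $p$ is false. Let $k$ be algebraically closed and let $G$ be an ordinary elliptic curve defined over $\F_p$. Then $G\otimes\Z_{(p)}$ is a homotopy invariant sheaf with transfers, and Theorem~\ref{tamefacts}(iv) gives
\[
\RG_t(\A^1,G\otimes\Z_{(p)})=\RG_\et(\PP^1,G\otimes\Z_{(p)}).
\]
On $\PP^1_\et$, the Frobenius isogeny of $G$ is injective with cokernel $\nu_1(1)$, and $H^1(\PP^1,\nu_1(1))=\Z/p$. So the complex above has nonzero cohomology in degree $1$ or $2$. This is why we do not argue sheaf by sheaf. We make no claim about the category of effective tame motives.
\end{remark}

\section{The rigidity theorem}

\begin{theorem}[Rigidity at the characteristic]\label{main}
Let $k$ be a perfect field of characteristic $p>0$, and assume resolution of singularities over $k$. Then there is a symmetric monoidal equivalence
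\[
\rho:\DM_t(k)^\wedge\xrightarrow{\ \sim\ }\FG(k)
\]
with $\rho(\Z(1))\simeq\one\{1\}$ and $\rho(M(Y))\simeq\cH(Y)^\vee$, naturally for smooth projective $Y$. It sends the completions of geometric motives to perfect $F$-gauges. For every $r\ge1$ it induces an equivalence
\[
\DM_t(k,\Z/p^r)\simeq\FG(k,\Z/p^r).
\]
\end{theorem}

\begin{proof}
Put $\cP=\DM_t^\proj(k)$. By Theorem~\ref{hi} and Proposition~\ref{realization}, we have a fully faithful symmetric monoidal functor $\rho_t:\cP\to\Perf(k)$. The inclusion of $\cP$ and the functor $\rho_t$ extend to colimit preserving symmetric monoidal functors
\[
\DM_t(k)^\wedge\longleftarrow\mathrm{Ind}(\cP)^\wedge\longrightarrow\FG(k).
\]
The objects $P/p$ with $P\in\cP$ are compact generators of the middle category, and both functors are fully faithful on them. Their images are compact, by Lemma~\ref{compact} on the left and by \eqref{sections} on the right. Hence both functors are fully faithful, and it remains to see that their images generate.

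On the right, this is Proposition~\ref{generator}. On the left, let $X$ have a good compactification $(\bar X,D)$. The Gysin triangles \cite[\S3.5]{Voe} show that $M(X)$ lies in the thick subcategory generated by the $M(D_I)(|I|)$. By Mayer--Vietoris, $\cP$ therefore contains the completion of every geometric motive. So both functors are equivalences, and we obtain $\rho$.

The endomorphism ring spectrum of the unit of $\FG(k)$ has connective cover $\Z_p$. It thus has a unique structure of commutative $\Z$-algebra. So $\rho$ is $\Z$-linear, and the last assertion follows by passing to $\Z/p^r$-modules.
\end{proof}

\begin{corollary}\label{consequences}
Assume resolution of singularities over $k$.
\begin{enumerate}[\rm (i)]
\item The kernel of $\DM_t(k)\to\DM_\et(k)$ is equivalent to $\FG(k)$.
\item $\FG(k)$ is equivalent to the full subcategory of Voevodsky's category $\DM_\Nis(k)$ formed by the $p$-complete objects with tame hyperdescent.
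\item The Tate twists of the motive of the single surface $E^2$ generate $\DM_t(k)^\wedge$.
\item A morphism of geometric tame motives is an equivalence modulo $p$ if and only if it becomes an equivalence under $M\mapsto\rho(M)_\Hdg$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertions (i) and (ii) follow from Theorem~\ref{tamefacts}(i), since the kernel in (i) is $\DM_t(k)_{p^\infty}$. Assertion (iii) is Proposition~\ref{generator}. Assertion (iv) is Nakayama's lemma for perfect graded $R$-complexes.
\end{proof}

\begin{corollary}
Assume resolution of singularities over $k$. The category of compact objects of $\DM_t(k,\F_p)$ has exactly three thick tensor ideals: zero, the whole category, and the kernel of the de Rham realization $M\mapsto\rho(M)^{-\infty}$.
\end{corollary}

\begin{proof}
We argue in $\FG(k,\F_p)$. Its unit is compact and it has dualizable generators. So its compact objects are the dualizable ones, that is, those which are perfect over $R/p$. Let $M\ne0$ be such an object. The thick tensor ideal generated by $M$ is determined by its right orthogonal \cite{Nee}, which consists of all $N$ with $M^\vee\otimes N=0$.

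By Nakayama's lemma $M\otimes_{R/p}k\ne0$. So Lemma~\ref{generic} shows that $M^\vee\otimes N=0$ if and only if
\[
N\otimes_{R/p}k=0\quad\text{and}\quad M^{-\infty}\otimes_kN^{-\infty}=0.
\]
If $M^{-\infty}\ne0$, the orthogonal is zero and $M$ generates the unit ideal. All nonzero $M$ with $M^{-\infty}=0$ have the same orthogonal, so they generate the same ideal. The Koszul complex of $(u,t)$ over $R/p$ is such an object.
\end{proof}

\section{Tame motives with integral coefficients}

In this section we assume resolution of singularities over $k$. We also write $\rho:\DM_t^\gm(k)\to\Perf(k)$ for the composite of completion and $\rho$. By Theorem~\ref{main},
\begin{equation}\label{completion}
\map(\rho M,\rho N)\simeq\map(M,N)^\wedge_p .
\end{equation}
We call an object \emph{$p$-torsion} if its identity is killed by a power of $p$.

\begin{proposition}\label{torsion}
The functor $\rho$ is an equivalence between the $p$-torsion objects of $\DM_t^\gm(k)$ and those of $\Perf(k)$. In particular, $p$-torsion geometric tame motives carry a bounded $t$-structure with noetherian heart. This heart contains the category of finite commutative $k$-group schemes of $p$-power order as a full subcategory.
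\end{proposition}

\begin{proof}
If $M$ is $p$-torsion, the completion in \eqref{completion} is superfluous. So $\rho$ is fully faithful on $p$-torsion objects. If $P\in\Perf(k)$ is killed by $p^r$, it is a direct summand of $P/p^r$ and hence compact in $\FG(k)$. By Lemma~\ref{compact} and Theorem~\ref{main}, it lies in the thick subcategory generated by the objects $\rho(M(X)(n)/p)$. This proves essential surjectivity.

The ring $R$ is regular, so a graded $R$-complex is perfect if and only if its total cohomology is finitely generated. The standard $t$-structure therefore restricts to $p$-torsion perfect $F$-gauges. Its heart contains the Dieudonn\'e modules of finite length as a full subcategory \cite[\S2.3]{FJ}, and we conclude by covariant Dieudonn\'e theory.
\end{proof}

For example, $\alpha_p$ defines a geometric tame motive with endomorphism ring $k$.

\medskip
Let $\Isoc(k)$ be the category of perfect complexes $V$ over $W[1/p]$ with an equivalence $\sigma^*V\simeq V$. For $P\in\Perf(k)$, the colimits defining $P^{\pm\infty}$ stabilize, and $u$ and $t$ become invertible after inverting $p$. Hence
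\[
P^{-\infty}[1/p]\simeq P^0[1/p]\simeq P^\infty[1/p],
\]
and $\varphi$ makes this complex an object $P[1/p]$ of $\Isoc(k)$. Formula \eqref{sections}, applied to $P^\vee\otimes Q$, gives
\begin{equation}\label{isoc}
\map(P[1/p],Q[1/p])\simeq\map(P,Q)[1/p].
\end{equation}
By Theorem~\ref{tamefacts}(i) and Lemma~\ref{compact}, the category $\DM_\et^\gm(k)$ is obtained from $\DM_t^\gm(k)$ by inverting $p$ in the mapping spectra and passing to the idempotent completion. Therefore $M\mapsto\rho(M)[1/p]$ factors uniquely through a functor $\rho_{\mathrm{crys}}:\DM_\et^\gm(k)\to\Isoc(k)$. It sends the motive of a smooth projective variety to its rational crystalline homology.

\begin{theorem}[Structure of geometric tame motives]\label{integral}
Let $k$ be a perfect field of characteristic $p>0$, and assume resolution of singularities over $k$. Then the square
\[
\begin{tikzcd}
\DM_t^\gm(k)\arrow[r,"\rho"]\arrow[d]&\Perf(k)\arrow[d]\\
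\DM_\et^\gm(k)\arrow[r,"\rho_{\mathrm{crys}}"]&\Isoc(k)
\end{tikzcd}
\]
of symmetric monoidal $\infty$-categories is cartesian.
\end{theorem}

\begin{proof}
Let $\Phi$ be the functor from $\DM_t^\gm(k)$ to the fibre product. For geometric tame motives $M$ and $N$ put $K=\map(M,N)$. By Lemma~\ref{compact}, \eqref{completion} and \eqref{isoc}, the map induced by $\Phi$ on mapping spectra is
\[
K\longrightarrow K[1/p]\times_{K^\wedge_p[1/p]}K^\wedge_p.
\]
This is an equivalence for every spectrum $K$, so $\Phi$ is fully faithful.

An object of the fibre product is a triple $Z=(L,P,\alpha)$ with $L\in\DM_\et^\gm(k)$, $P\in\Perf(k)$ and $\alpha:\rho_{\mathrm{crys}}(L)\simeq P[1/p]$. Suppose first that $L$ is the image of some $M\in\DM_t^\gm(k)$. Since $p$ is an automorphism of $L$, multiplying $\alpha$ by a power of $p$ does not change the isomorphism class of $Z$. By \eqref{isoc}, we may thus assume that $\alpha$ comes from a morphism $g:\rho(M)\to P$. Again by \eqref{isoc}, the fibre of $g$ is $p$-torsion. By Proposition~\ref{torsion}, it has the form $\rho(C)$ for a $p$-torsion geometric motive $C$. By \eqref{completion}, the morphism $\rho(C)\to\rho(M)$ lifts to a morphism $C\to M$. Its cone $M'$ satisfies $\Phi(M')\simeq Z$.

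In general, $L$ is a direct summand of the image of some $M$, cut out by an idempotent $e$. Then $L\oplus L[1]$ is the cone of $p^s(1-e)$ for every $s\ge0$. For large $s$ this endomorphism lifts to $M$, so $L\oplus L[1]$ comes from $\DM_t^\gm(k)$. By the first case, $Z\oplus Z[1]$ lies in the essential image of $\Phi$. As $\Phi$ is fully faithful and $\DM_t^\gm(k)$ is idempotent complete, so does $Z$.
\end{proof}

\end{document}
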